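# Coherent states and the Born–Oppenheimer approximation at fixed spin: Landau–Lifshitz dynamics and quantum fields for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The usual classical limit of a quantum system built from a compact Lie group dilates the highest weight. We prove a classical limit in which the representation is fixed and only the graph grows. The systems are nearest-neighbour ferromagnets in any dimension, with spins in any irreducible representation of any compact semisimple Lie group. They include the spin-½ Heisenberg model. For all states of finite macroscopic energy, the magnetisation converges along subsequences, for all times, to a random weak solution of a Landau–Lifshitz equation on the coadjoint orbit. Well-prepared states follow the smooth solution as long as it exists. No mean-field scaling or ergodic hypothesis is used. For the Heisenberg coupling, the effective Hamiltonian equals the coherent state expectation value if and only if the orbit is Hermitian symmetric. In that case, and in dimension at most three, the fluctuations converge to a free quantum field on the time-dependent classical background.

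**Contents.** I. Introduction. II. The effective Hamiltonian at fixed highest weight. III. On the macroscopic dynamics for compact Lie groups. IV. Quantum fields on the classical background. V. Conclusions and perspectives.

## I. Introduction

Stottmeister and Thiemann [1] propose to recover a classical geometry, and quantum fields propagating on it, from loop quantum gravity-type models by space adiabatic perturbation theory [2]. Two features of these models stand in the way. The slow variables do not commute [3], and the representation theory of a compact group is rigid. For non-Abelian groups, part II of [1] can introduce an adiabatic parameter only by dilating the momenta. On a coadjoint orbit this replaces the highest weight $\lambda$ by $\varepsilon^{-1}\lambda$.

The same dilation underlies the limit theorems of Lieb and Simon [4], and the analysis of loop quantum gravity by Han and Liu [5], where the spins become large before the graph is refined. A macroscopic geometry, however, is expected to consist of very many quanta of small spin. This raises three questions. Does unitary dynamics at fixed $\lambda$ produce a classical field equation? Is its Hamiltonian the lower symbol of the quantum Hamiltonian? Do quantum fields emerge on its solutions?

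We study these questions for the basic interacting system with non-commuting slow variables, the ferromagnet on a cubic graph. The adiabatic parameter $\varepsilon$ is the ratio of the edge length to the size of the system. Our results are the following.

1. The macroscopic dynamics is a Landau–Lifshitz equation, for every group, representation and dimension (Theorem III.1).
2. Its Hamiltonian contains a Born–Oppenheimer correction of the same order as the lower symbol. For the Heisenberg coupling, the correction vanishes exactly for Hermitian symmetric orbits (Proposition II.5).
3. For these orbits and $d\le3$, the multi-time correlation functions of the fluctuations converge, at rate $\varepsilon^{1/2}$, to those of the quantised linearised equation (Theorem IV.1).

The dynamics is not that of a gravitational Hamiltonian, and we do not derive Einstein's equations.

The Landau–Lifshitz equation dates from 1935 [6]. Its rigorous derivations from quantum spins by Moser, Prets and Spitzer [7] and by Fröhlich, Knowles and Lenzmann [8] use large spins or mean-field interactions, and the fluctuation theorem of Michoel and Nachtergaele [9] uses large spins. At fixed spin, the equation has been obtained from formal path integrals (cf. [10]), while the spin-wave approximation has been proved for the free energy [11]. We know of no earlier proof of the dynamical limit at fixed spin and fixed range, even for spin ½. For comparison, the Euler limit of Nachtergaele and Yau [12] assumes ergodicity, and the Gross–Pitaevskii limit [13] concerns dilute gases. Here, the reversed spins may have density of order one.

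The article is organised as follows.

In section II, we define the effective Hamiltonian by a variational problem for the fast degrees of freedom. Its analysis rests on a classification of closed forms, modelled on Varadhan's method for stochastic non-gradient systems [14].

In section III, we prove the macroscopic limit. We combine limit measures of Wigner type (cf. [15]) with a quantum version of two-scale convergence (cf. [16]). The passage to smooth solutions is a weak–strong uniqueness argument of the kind given in [17].

In section IV, we treat the fluctuations by a relative energy estimate, in the spirit of the methods of Yau and Pickl [18]. Section V lists what remains open.

## II. The effective Hamiltonian at fixed highest weight

### A. Spins on a cubic graph

We fix a dimension $d\ge1$, a compact connected semisimple Lie group $G$, and a non-trivial irreducible unitary representation $(\pi,V)$. We write $\xi\cdot\eta$ for an invariant inner product on $\mathfrak g$ and $\xi\wedge\eta$ for the Lie bracket. The spin $S$ is defined by $\xi\cdot S=\mathrm i\,d\pi(\xi)$, so that $[\xi\cdot S,\eta\cdot S]=\mathrm i(\xi\wedge\eta)\cdot S$.

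Let $v$ be a unit highest weight vector, $\lambda=\langle v,Sv\rangle$, and $\mathcal O\subset\mathfrak g$ the orbit of $\lambda$. The coherent state $v_m$, $m\in\mathcal O$, satisfies $\langle v_m,Sv_m\rangle=m$. Conjugating $z$ into the dominant chamber shows that, for $|z|\le|\lambda|$,

$$|\lambda|^2-z\cdot S\ge0,\qquad \ker(|\lambda|^2-z\cdot S)=\begin{cases}\mathbb Cv_z,&z\in\mathcal O,\\ 0,&z\notin\mathcal O.\end{cases}\tag{2.1}$$

Let $R_\lambda$ be the set of roots with $\lambda\cdot\alpha>0$. For $\alpha\in R_\lambda$, let $w_\alpha$ be the normalised vector $E_{-\alpha}v$, and let $\mathcal T$ be the span of these vectors. It contains $\hat\xi:=\xi\cdot(S-\lambda)v$ for every $\xi$. We say that $c\in\mathcal T$ *represents* $\eta\in T_\lambda\mathcal O$ if $\xi\cdot\eta=2\operatorname{Re}\langle\hat\xi,c\rangle$ for all $\xi$. This is a real-linear isomorphism, which maps $\mathbb Cw_\alpha$ to the real root plane of $\alpha$. These notions are transported to other points of $\mathcal O$ by $G$.

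**Definition II.1.** A *ferromagnetic coupling* is an operator $h\ge0$ on $V\otimes V$ that commutes with $G$ and with the exchange of the factors, and whose kernel is the irreducible component containing $v\otimes v$. We write $\Pi$ for the projection onto the kernel, and take $h^{-1/2}$ on its complement. The *Heisenberg coupling* is $h^0_{xy}=|\lambda|^2-S_x\cdot S_y$.

For $\varepsilon^{-1}\in\mathbb N$, we place a copy of $V$ at each site $x\in(\mathbb Z/\varepsilon^{-1}\mathbb Z)^d$, located at $\varepsilon x\in\mathbb T^d$. The edge from $x$ to $x+\mathbf e_j$ is $e=(x,j)$. The Hamiltonian is

$$H=\varepsilon^{-2}\sum_eh_e+\sum_xU_x ,\tag{2.2}$$

where the $U_x$ are the translates of a fixed self-adjoint operator $U$ on finitely many sites. The expectation of $U$ with all spins in the state $v_m$ is denoted by $u(m)$. For $U=0$, the factor $\varepsilon^{-2}$ only fixes the unit of time.

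**Examples II.2.** For $G=SU(2)$ and $h=h^0$, this is the Heisenberg ferromagnet, possibly with a weak anisotropy or field. Gauge invariant spin networks on the three-dimensional cubic graph with spin ½ on every edge also fit the setting. Their intertwiner spaces are copies of $V=\mathbb C^5$, and one may take $G=SU(5)$.

**Lemma II.3.** *The operator $h^0$ is a ferromagnetic coupling. For every ferromagnetic coupling $h$:*

1. *If $\gamma$ is a path from $x$ to $y\ne x$, then $\|(h^0_{xy})^{1/2}\psi\|\le C\sum_{e\in\gamma}\|h_e^{1/2}\psi\|$.*
2. *On a cube $\Lambda$ of side $R$, the non-zero eigenvalues of $\sum_{e\subset\Lambda}h_e$ are at least $1/(CR^2)$.*

**Proof** (cp. [11]). On $n$ sites, $\sum_{x\ne y}h^0_{xy}$ is a constant minus the total Casimir operator. On a component of highest weight $\mu$, it equals

$$(n\lambda-\mu)\cdot(n\lambda+\mu+2\rho)\ge n\,\lambda\cdot(n\lambda-\mu),$$

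where $\rho$ is half the sum of the positive roots. By (2.1), this is at least $n/C$ unless $\mu=n\lambda$, when it vanishes. The case $n=2$ gives the first assertion.

The kernel of $h$ consists of symmetric tensors. Thus, the transposition along $e$ moves $\psi$ by at most $C\|h_e^{1/2}\psi\|$. Conjugating $h^0_{xy}$ to an edge by transpositions along $\gamma$ gives 1.

Joining all pairs in $\Lambda$ by coordinate paths uses each edge at most $CR^{d+1}$ times. Hence $\sum_{x\ne y}h^0_{xy}\le CR^{d+2}\sum_eh_e$. Every $h_e$ vanishes on the component of highest weight $n\lambda$, so 2 follows. □

### B. The cell problem

On $\mathbb Z^d$, let $\Omega=\bigotimes v$. A vector is *local* if it differs from $\Omega$ in finitely many tensor factors, and $\mathcal H$ is the completion of the local vectors. Translations are denoted by $\tau_x$, and $w^{(x)}$ is $\Omega$ with the factor at $x$ replaced by $w$.

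**Definition II.4.** A *form* is an element $\omega\in\mathcal H^d$, extended to all edges by $\omega_{(x,j)}=\tau_x\omega_j$. It is *closed* if $\sum_e\langle Y_e,\omega_e\rangle=0$ for every finite family of local vectors with $\sum_eh_e^{1/2}Y_e=0$. For a local vector $F$ and a *slope* $c\in\mathcal T^d$, we put

$$(dF)_j=\sum_xh_{(0,j)}^{1/2}\tau_xF,\qquad \omega^c_j=h_{(0,j)}^{1/2}\,c_j^{(\mathbf e_j)} .$$

The first sum is finite. The *stiffness* $D\in\operatorname{End}\mathcal T$ is defined by

$$\sum_j\langle c_j,Dc_j\rangle=\inf_F\|\omega^c+dF\|^2 .\tag{2.3}$$

The choice $F=0$ gives the energy of a slowly twisted product of coherent states. The infimum lets the fast degrees of freedom relax.

The right side of (2.3) is a Hermitian form on $\mathcal T^d$, invariant under the symmetries of $\mathbb Z^d$ and the stabiliser of $\lambda$. It therefore has the stated shape, and

$$Dw_\alpha=\sigma_\alpha\,(\lambda\cdot\alpha)\,w_\alpha$$

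for certain numbers $\sigma_\alpha$. For $w\in\mathcal T$, a telescoping sum gives

$$\big\langle h_{(0,j)}^{-1/2}\big(w^{(\mathbf e_j)}-w^{(0)}\big),\,(\omega^c+dF)_j\big\rangle=\langle w,c_j\rangle .\tag{2.4}$$

In particular, $\sigma_\alpha>0$.

Let $\sigma_\lambda$ act as $\sigma_\alpha$ on the root plane of $\alpha\in R_\lambda$ and as $1$ on the stabiliser algebra. We extend it equivariantly to $\sigma_m$, $m\in\mathcal O$. If $c$ represents $\eta$, then

$$\langle c,Dc\rangle=\tfrac12\,\eta\cdot\sigma_\lambda\eta,\qquad 2\operatorname{Re}\langle \mathrm i\hat\xi,Dc\rangle=-\xi\cdot(\lambda\wedge\sigma_\lambda\eta).\tag{2.5}$$

Indeed, the expectations of $h^0_{xy}$ and $\mathrm i[h^0_{xy},\xi\cdot S_y]$ in $v\otimes v_m$ are $\frac12|\lambda-m|^2$ and $-\xi\cdot(\lambda\wedge m)$. Expanding them at $m=\lambda$ gives (2.5) with every $\sigma_\alpha$ replaced by $1$. It remains to rescale each root plane.

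**Proposition II.5.** *For $h=h^0$, we have $\sigma_\alpha\le1$, with strict inequality exactly when $\alpha$ is a sum of two elements of $R_\lambda$. Hence $\sigma=1$ if and only if $G/G_\lambda$ is a Hermitian symmetric space.*

**Proof.** Take $c=(w_\alpha,0,\dots,0)$. Then $\|\omega^c\|^2=\lambda\cdot\alpha$. So $\sigma_\alpha\le1$, with equality if and only if $\langle\omega^c,dF\rangle=\sum_x\langle Z,\tau_xF\rangle$ vanishes for all $F$. Here, with suitably normalised root operators,

$$Z=h^0(v\otimes w_\alpha)=(\lambda\cdot\alpha)(v\otimes w_\alpha-w_\alpha\otimes v)-Z_2,\qquad Z_2=\sum_{\beta\in R_\lambda\setminus\{\alpha\}}E_{-\beta}v\otimes E_\beta w_\alpha .$$

The first term of $Z$ telescopes, and $F=Z_2$ gives $-\|Z_2\|^2$. Equality is therefore equivalent to $Z_2=0$.

Now $E_\beta E_{-\alpha}v=[E_\beta,E_{-\alpha}]v$ is non-zero exactly when $\alpha-\beta\in R_\lambda$. Finally, the absence of such sums means that the root spaces of $R_\lambda$ commute, which characterises Hermitian symmetric spaces. □

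The next theorem will take the place of an ergodic hypothesis.

**Theorem II.6.** *Every closed form is the sum of some $\omega^c$ and a limit of forms $dF$.*

**Proof.** Let $n$ be the operator on $V$ whose value on the weight space of $\nu$ is the height of $\lambda-\nu$. Its kernel is $\mathbb Cv$, and $n_x+n_y$ commutes with $h_{xy}$. The forms described in the theorem constitute a closed subspace. We may thus assume that the closed form $\omega$ lies in a sector $\sum_xn_x=k$. Closedness gives $\omega_j\perp\Omega$, so we may take $k\ge1$.

Let $p_\Lambda$ project onto the vectors that agree with $\Omega$ outside $\Lambda=[-R,R]^d$. By closedness and Lemma II.3, there is $\Phi=p_\Lambda\Phi$ in the same sector with

$$h_e^{1/2}\Phi=p_\Lambda\omega_e\quad(e\subset\Lambda),\qquad\|\Phi\|^2\le CR^{d+2}.$$

Choose $0\le\chi\in C_c^\infty((-1,1)^d)$ with $\int\chi^k=1$, and put

$$\chi_x=\chi(x/R),\qquad M=\prod_x\chi_x^{\,n_x}\quad(0^0=1),\qquad F=R^{-d}M\Phi .$$

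Fix $j$. For $e=(x,j)$ and $y=x+\mathbf e_j$, let $M_e$ be $M$ with $\chi_y$ replaced by $\chi_x$. It commutes with $h_e$. By the mean value theorem, $M-M_e=R^{-1}n_yL_e$, where $L_e$ is a uniformly bounded function of the $n_z$. On configurations within a fixed distance of $x$, it equals $(\chi^{k-1}\partial_j\chi)(x/R)+O(1/R)$.

For large $R$, only edges $e\subset\Lambda$ contribute to $dF$, and

$$(dF)_j=R^{-d}\sum_x\tau_{-x}M_e\tau_x\,\omega_j+h_{(0,j)}^{1/2}Z_R,\qquad Z_R=R^{-d-1}\sum_x\tau_{-x}n_yL_e\Phi .$$

The multiplication operator in the first term is uniformly bounded and tends to $\int\chi^k=1$ on each configuration. So this term tends to $\omega_j$. Since $\sum_yn_y^2\le k^2$, we also have $\|Z_R\|\le CR^{-d/2-1}\|\Phi\|\le C$.

To identify the weak limit points of $Z_R$, put

$$\Theta_R=R^{-d-1}\sum_x(\chi^{k-1}\partial_j\chi)(x/R)\,\tau_{-x}\Phi .$$

For a fixed cube $\Lambda'$, we have $p_{\Lambda'}\le\sum_{z\in\Lambda'}n_z$ on our sector. The preceding estimate therefore shows that $p_{\Lambda'}\Theta_R$ is bounded and that $p_{\Lambda'}(Z_R-n_{\mathbf e_j}\Theta_R)\to0$. Moreover, $h_e^{1/2}\Theta_R=O(1/R)$ for each fixed $e$.

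Along a subsequence, $Z_R$ converges weakly to some $Z\in\mathcal H$, and $\Theta_R$ converges componentwise to a formal vector $\Theta$ with $n_{\mathbf e_j}\Theta=Z$. Every $h_e$ annihilates $\Theta$, so $\Theta$ is invariant under finite permutations of the sites. A component of $\Theta$ with two or more excited sites would have infinitely many copies in which $\mathbf e_j$ is excited. This is incompatible with $Z\in\mathcal H$.

Hence $\Theta=\sum_xw^{(x)}$, with $nw=kw$ and $h^0(w\otimes v+v\otimes w)=0$. Contracting the second factor with $v$ gives $(|\lambda|^2-\lambda\cdot S)w\in\mathbb Cv\oplus\mathcal T$, and thus $w\in\mathcal T$.

Put $c_j=kw$, and repeat the argument for each $j$. Then $dF$ converges weakly to $\omega+\omega^c$. The weak and norm closures of a subspace coincide, which proves the theorem. □

### C. The classical equation

For $m:\mathbb T^d\to\mathcal O$, the effective Hamiltonian and the Landau–Lifshitz equation are

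$$\mathcal E(m)=\int_{\mathbb T^d}\Big(\tfrac12\sum_j\partial_jm\cdot\sigma_m\partial_jm+u(m)\Big),\tag{2.6}$$

$$\partial_tm=\sum_j\partial_j(m\wedge\sigma_m\partial_jm)+\nabla u(m)\wedge m .\tag{2.7}$$

For $\sigma=1$ and $u=0$, this is $\partial_tm=m\wedge\Delta m$. A *weak solution* is a distributional solution in $L^2([0,T];H^1(\mathbb T^d,\mathcal O))$ that is weakly continuous in time with values in $L^2$.

Extend $u$ and $\sigma$ smoothly to $\mathfrak g$, keeping $\sigma$ positive definite. Let $B=\delta\mathcal E/\delta m$, and let $B'$ be the Hessian of $\mathcal E$. Varying $\mathcal E$ in the directions $\phi\wedge m$ shows that (2.7) reads $\partial_tm=B\wedge m$ for smooth $m$. In particular, smooth solutions conserve $\mathcal E$.

At a smooth solution $\bar m$, the linearisation of $B\wedge m$ and its adjoint are

$$\mathcal L\eta=B\wedge\eta+B'\eta\wedge\bar m,\qquad\mathcal L^*\phi=-B\wedge\phi+B'(\bar m\wedge\phi).$$

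The Jacobi identity and direct substitution give, respectively,

$$(\partial_t-\mathcal L)(\phi\wedge\bar m)=(\partial_t\phi+\mathcal L^*\phi)\wedge\bar m,\tag{2.8}$$

$$\partial_t\ell+\mathcal L^*\ell=0\qquad\text{for }\ell=B+M\bar m,\quad M\in\mathbb R.\tag{2.9}$$

## III. On the macroscopic dynamics for compact Lie groups

We write $\operatorname{Av}_x=\varepsilon^d\sum_x$. For smooth $\phi:\mathbb T^d\to\mathfrak g$, let $S[\phi]=\operatorname{Av}_x\phi(\varepsilon x)\cdot S_x$ and $m[\phi]=\int\phi\cdot m$. A *macroscopic observable* $P$ is a polynomial in finitely many $S[\phi]$, and $P(m)$ is the same polynomial in the $m[\phi]$. Expectations in $\psi=e^{-\mathrm itH}\psi_\varepsilon$ are denoted by $\langle\,\cdot\,\rangle_t$.

**Theorem III.1.** *Let $h$ be any ferromagnetic coupling and $T>0$. Let $\psi_\varepsilon$ be unit vectors with $\varepsilon^d\langle H\rangle_0\to\mathsf E<\infty$ as $\varepsilon\to0$.*

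1. *There are a subsequence and a probability measure $\mathbb P$ on the weak solutions of (2.7) such that, for every macroscopic $P$ and uniformly in $t\in[0,T]$,*
$$\langle P\rangle_t\longrightarrow\int P(m(t))\,d\mathbb P .$$
*Moreover, $\int\mathcal E(m(t))\,d\mathbb P\le\mathsf E$ for almost every $t$.*
2. *Let $\bar m$ be a smooth solution on $[0,T]$. Suppose that $\langle S[\phi]\rangle_0\to\bar m(0)[\phi]$ for all $\phi$, and that $\mathsf E=\mathcal E(\bar m(0))$. Then $\mathbb P$ is concentrated on $\bar m$, and the whole sequence converges.*
3. *States as in 2 exist for every smooth initial profile. If $h=h^0$ and $\mathcal O$ is Hermitian symmetric, products of coherent states qualify.*

We prepare the proof in two subsections.

### A. Local equilibrium

Conservation of energy and Lemma II.3 give, uniformly in $t$,

$$\operatorname{Av}_x\langle h_{(x,j)}\rangle_t\le C\varepsilon^2,\qquad\operatorname{Av}_x\langle h^0_{x,x+y}\rangle_t\le C\varepsilon^2|y|^2\quad(y\ne0).\tag{3.1}$$

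Macroscopic observables commute with each other and with local operators up to $O(\varepsilon^d)$ in norm. For $G$-invariant local operators, such as functions of $h_e$, the error is $O(\varepsilon^{d+1})$.

Call a self-adjoint operator $A$ on an edge a *current* if $\Pi A\Pi=0$. Then

$$A=h^{1/2}A'+A'^*h^{1/2}+\Pi^\perp A\Pi^\perp,\qquad A'=h^{-1/2}A\Pi .\tag{3.2}$$

Consequently, for macroscopic $P_1,P_2$,

$$|\langle P_1A_eP_2\rangle_t|\le C\|h_e^{1/2}\psi\|+C\varepsilon^{d+1}.\tag{3.3}$$

Examples of currents are $\xi\cdot(S_{x+\mathbf e_j}-S_x)$ and $J_{(x,j)}(\xi)=\mathrm i[h_{(x,j)},\xi\cdot S_{x+\mathbf e_j}]$. With $\partial_j^\varepsilon$ the difference quotient, invariance of $h$ gives

$$\mathrm i[H,S[\phi]]=\operatorname{Av}_x\Big(\varepsilon^{-1}\sum_jJ_{(x,j)}\big(\partial^\varepsilon_j\phi(\varepsilon x)\big)+\mathrm i\Big[U_x,\phi(\varepsilon x)\cdot\sum_yS_y\Big]\Big)+O(\varepsilon).\tag{3.4}$$

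By (3.1) and (3.3), the functions $\langle P\rangle_t$ are Lipschitz in $t$, uniformly in $\varepsilon$. Along a subsequence, they all converge uniformly.

Modulo sequences that tend to zero in norm, the $S[\phi]$ generate a commutative $C^*$-algebra, in which $\|S[\phi]\|\le|\lambda|\,\|\phi\|_{L^1}$. The limits are therefore given by probability measures $\mu_t$ on the weakly compact set

$$\mathcal X=\{m\in L^2(\mathbb T^d,\mathfrak g):|m|\le|\lambda|\}.$$

We put $d\nu=dt\,dr\,d\mu_t(m)$ on $[0,T]\times\mathbb T^d\times\mathcal X$.

Let $\rho_\delta\ge0$ be a smooth mollifier of width $\delta$, and let $\bar S_x=\operatorname{Av}_y\rho_\delta(\varepsilon x-\varepsilon y)S_y$. A *test operator* $Y$ is a finite sum of terms $\varphi(t,r)f(z)P(m)A$, where $\varphi$ is smooth, $f$ is a polynomial on $\mathfrak g$, and $A$ is a local operator. Its lattice version $Y_x$ is the sum of the terms $\varphi(t,\varepsilon x)A_xf(\bar S_x)P$.

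We abbreviate

$$\operatorname{Lim}=\lim_{\delta\to0}\lim_{\varepsilon\to0}\int_0^Tdt\,\operatorname{Av}_x ,$$

taking both limits along ultrafilters. In integrals against $\nu$, we always put $z=m(r)$ and $\Omega=\bigotimes v_{m(r)}$.

**Lemma III.2.** *We have $m(r)\in\mathcal O$ for $\nu$-almost every $(t,r,m)$, and*

$$\operatorname{Lim}\langle Y_x\rangle_t=\int\langle\Omega,Y\Omega\rangle\,d\nu .$$

**Proof.** Fix a cube $\Lambda$ containing the supports of the local operators. The map $Y\mapsto Y_x$ respects products and adjoints up to errors that vanish in norm. So the left side defines a positive functional on the continuous $\operatorname{End}V^{\otimes\Lambda}$-valued functions of $(t,r,m,z)$, $|z|\le|\lambda|$.

On scalar functions and at fixed $\delta$, this functional is integration against $\nu$ with $z=(\rho_\delta*m)(r)$. As $\delta\to0$, this becomes $z=m(r)$.

By (3.1), $\operatorname{Av}_x\langle|\lambda|^2-\bar S_x\cdot S_{x+y}\rangle_t=O(\delta^2)+o(1)$. The functional thus vanishes on the non-negative elements $|\lambda|^2-z\cdot S_y$, $y\in\Lambda$. Both claims follow from (2.1). □

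### B. The fast degrees of freedom

Lemma III.2 does not determine the currents in (3.4), because of the factor $\varepsilon^{-1}$. For this we need the first correction to local equilibrium.

We identify the Hilbert spaces built on the vectors $\bigotimes v_z$ with $\mathcal H$ by a Borel section $\mathcal O\to G$. The sections $Y\Omega$ are then dense in $L^2(\nu;\mathcal H)$, and $\operatorname{Lim}\|Y_x\psi\|^2=\|Y\Omega\|^2_{L^2(\nu)}$. By (3.1) and the Riesz theorem, there is a form $\omega\in L^2(\nu;\mathcal H^d)$ such that

$$\operatorname{Lim}\big\langle Y_x\psi,\ \varepsilon^{-1}h_{x+e}^{1/2}\psi\big\rangle=\int\langle Y\Omega,\omega_e\rangle\,d\nu .\tag{3.5}$$

This defines $\omega$ for $e=(0,j)$. It holds for every other edge by a shift of $x$, which changes $\varphi$ and $\bar S_x$ by $O(\varepsilon)$. For smooth $\theta(t)\ge0$, the Cauchy–Schwarz inequality gives

$$\int\theta\,\|\omega\|^2\,d\nu\le\operatorname{Lim}\,\theta\,\varepsilon^{-2}\sum_j\langle h_{(x,j)}\rangle_t .\tag{3.6}$$

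**Lemma III.3.** *Almost everywhere, $\omega$ is closed and orthogonal to all $dF$.*

**Proof.** For a cube $\Lambda$, let $\Pi_\Lambda^\perp\le C_\Lambda\sum_{e\subset\Lambda}h_e$ be the projection onto the span of the ranges of the $h_e$, $e\subset\Lambda$. For test operators $Y^e$,

$$\sum_{e\subset\Lambda}\big\langle Y^e_x\psi,\varepsilon^{-1}h^{1/2}_{x+e}\psi\big\rangle=\Big\langle\sum_{e\subset\Lambda}h^{1/2}_{x+e}Y^e_x\psi,\ \varepsilon^{-1}\Pi^\perp_{x+\Lambda}\psi\Big\rangle .$$

Taking limits, we obtain

$$\Big|\int\sum_e\langle Y^e\Omega,\omega_e\rangle\,d\nu\Big|\le C_\Lambda\Big\|\sum_eh_e^{1/2}Y^e\Omega\Big\|_{L^2(\nu)}.$$

By density, this holds for arbitrary square integrable sections. So $\omega$ is closed almost everywhere.

Next, let $Y$ vanish near $t=0$ and $t=T$, and let its local operators be supported in $\Lambda$. Integrating the time derivative of $\varepsilon\operatorname{Av}_x\langle Y_x\rangle_t$ gives

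$$\operatorname{Lim}\ \varepsilon^{-1}\sum_e\langle[h_e,Y_x]\rangle_t=0,$$

since $\partial_tY_x$ and $[\sum_yU_y,Y_x]$ are bounded at fixed $\delta$.

If $e$ does not meet $x+\Lambda$, then $[h_e,Y_x]$ is a bounded combination of terms $\varepsilon^{d+1}A_xP_1J_e(\xi)P_2$. As $A_x$ commutes with $h_e$, the bound (3.3) applies. These edges contribute $O(\varepsilon)$ in total. To the finitely many remaining edges we apply (3.5), and find

$$\int\big(\langle\omega,d(Y\Omega)\rangle-\langle d(Y^*\Omega),\omega\rangle\big)\,d\nu=0 .$$

By density, this extends to all bounded measurable $Y$ with values in $\operatorname{End}V^{\otimes\Lambda}$. The choice $Y=|F\rangle\langle\Omega|$, with an arbitrary bounded section $F\perp\Omega$, removes the second term and proves the orthogonality. □

### C. Proof of Theorem III.1

*Part 1.* By Theorem II.6 and Lemma III.3, $\omega$ is almost everywhere the minimiser in (2.3) for some slope $c$. Thus,

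$$\|\omega\|^2=\sum_j\langle c_j,Dc_j\rangle,\qquad\langle\omega^{c'},\omega\rangle=\sum_j\langle c'_j,Dc_j\rangle\quad\text{for all slopes }c'.$$

For a current $A$ on the edge $(0,j)$, equations (3.1), (3.2) and (3.5) give

$$\operatorname{Lim}\,\varphi\,\varepsilon^{-1}\langle P_1A_xP_2\rangle_t=\int\varphi\,P_1P_2\ 2\operatorname{Re}\langle h^{-1/2}A\Omega,\omega_j\rangle\,d\nu .\tag{3.7}$$

First take $A=\xi\cdot(S_{\mathbf e_j}-S_0)$. We sum by parts on the left and use (2.4) on the right. This shows that $m\in H^1$ almost everywhere, and that $c_j$ represents $\partial_jm(r)$. The energy inequality now follows from (2.5), (3.6) and Lemma III.2.

Next take $A=J_{(0,j)}(\xi)$, for which $h^{-1/2}A\Omega=\mathrm i\,h^{1/2}\hat\xi^{(\mathbf e_j)}$. By (2.5), the last factor in (3.7) equals $-\xi\cdot(m\wedge\sigma_m\partial_jm)$. The expectation of $\mathrm i[U,\xi\cdot\sum_yS_y]$ in $\Omega$ is $\xi\cdot(\nabla u\wedge m)$.

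Let $\mathcal V(m)$ denote the right side of (2.7). By (3.4) and the Leibniz rule, we conclude that, in the sense of distributions,

$$\frac d{dt}\int P\,d\mu_t=\int\mathcal V(m)\Big[\frac{\delta P}{\delta m}\Big]\,d\mu_t .\tag{3.8}$$

We now use the superposition principle of Ambrosio and Trevisan [19, Theorem 7.1]. It concerns a weakly continuous family of probability measures on $\mathbb R^\infty$ that solves the continuity equation of a Borel vector field, each component of which is integrable in space and time. It asserts that the family consists of the marginals of a probability measure on integral curves.

In the coordinates given by the Fourier coefficients of $m$, (3.8) is such an equation, and the energy inequality supplies the integrability. Almost every integral curve stays in $\mathcal X$ and lies in $L^2([0,T];H^1(\mathbb T^d,\mathcal O))$. It is therefore a weak solution.

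*Part 2.* Put $\eta=m-\bar m$. Taylor expansion of (2.6) gives

$$\mathcal E(m)-\mathcal E(\bar m)\ge\eta[B]+C^{-1}\|\nabla\eta\|_2^2-C\|\eta\|_2^2 .$$

Also, $\bar m\cdot\eta=-\frac12|\eta|^2$. For $\ell=B+M\bar m$ with $M$ large, the energy inequality thus implies, for almost every $t$,

$$y(t):=-\int\eta[\ell]\,d\mathbb P\ \ge\ C^{-1}\int\|\eta\|_{H^1}^2\,d\mathbb P .$$

The integrand of $\mathcal V(m)[\ell]$ is smooth in $m$ and affine in $\nabla m$. Hence

$$\frac d{dt}\,\eta[\ell]=\eta[\zeta]+O(\|\eta\|^2_{H^1})$$

with a smooth field $\zeta$. Its tangential part is that of $\partial_t\ell+\mathcal L^*\ell$, which vanishes by (2.9). The normal part of $\eta$ is $O(|\eta|^2)$. Therefore $y'\le Cy$. Since $y(0)=0$, we obtain $\eta=0$.

*Part 3.* Let $m$ be a smooth profile, let $c(r)$ represent $\nabla m(r)$, and let $\theta>0$. There is a continuous family $W(r)$ of skew-adjoint operators on a fixed cube such that $F=W(r)\Omega$ comes within $\theta$ of the infimum (2.3) for the slope $c(r)$. Indeed, such a choice exists near each $r$, and local choices can be patched together by convexity. Put

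$$\psi_\varepsilon=e^{\varepsilon\mathcal W}\bigotimes_xv_{m(\varepsilon x)},\qquad\mathcal W=\sum_xW_x(\varepsilon x).$$

For local $A$, we have $e^{-\varepsilon\mathcal W}Ae^{\varepsilon\mathcal W}=A+\varepsilon[A,\mathcal W]+O(\varepsilon^2)$. So $\psi_\varepsilon$ has the profile $m$, and uniformly in $x$,

$$\varepsilon^{-1}\|h^{1/2}_{(x,j)}\psi_\varepsilon\|=\|(\omega^c+dF)_j\|+o(1).$$

The energy per site converges to a limit within $\theta$ of $\mathcal E(m)$, and we let $\theta\to0$ along a diagonal sequence. In the Hermitian symmetric Heisenberg case, Proposition II.5 allows $W=0$. □

**Remark III.4.** The lower symbol can predict the wrong dynamics even for coherent initial states. Let $h=h^0$, $U=0$ and $\sigma_\alpha<1$. Take a non-stationary smooth solution of $\partial_tm=m\wedge\Delta m$ with values in the orbit of $\lambda$ under the three-dimensional subgroup belonging to $\alpha$. On this sphere, (2.7) reads $\partial_tm=\sigma_\alpha\,m\wedge\Delta m$. By part 1, no sequence of states with finite macroscopic energy follows the given solution.

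## IV. Quantum fields on the classical background

In this section, $h=h^0$ and $\mathcal O$ is Hermitian symmetric. This covers every spin for $SU(2)$ and every rectangular Young diagram for $SU(n)$. We allow a field and an exchange anisotropy:

$$U_x=\mathsf f\cdot S_x+\sum_jS_x\cdot\mathsf A_jS_{x+\mathbf e_j},\qquad\mathsf A_j=\mathsf A_j^{T}.$$

We extend $\sigma$ by $1$, and $u$ by the corresponding quadratic polynomial.

Let $\bar m$ be a smooth solution of (2.7) on $[0,T]$ (cf. [20] for local existence of Schrödinger maps). We put $\bar m_x=\bar m(t,\varepsilon x)$ and $X_x=S_x-\bar m_x$. Let $q_x$ project onto $v_{\bar m_x}^\perp$ at the site $x$. The fluctuation field is

$$\Phi_t(\phi)=e^{\mathrm itH}\Big(\varepsilon^{d/2}\sum_x\phi(\varepsilon x)\cdot X_x\Big)e^{-\mathrm itH}.$$

On a Hermitian symmetric orbit, $\eta\mapsto m\wedge\eta$ is a parallel skew endomorphism of the tangent bundle. For tangent fields, the equation $\partial_t\eta=\mathcal L\eta$ therefore reads $\nabla_t\eta=\bar m\wedge\sum_j\nabla_j^2\eta$, up to terms of order zero. By the energy estimates for powers of $\sum_j\nabla_j^2$, this linear Schrödinger equation has unique smooth solutions.

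Let

$$\kappa=\varepsilon^{2-d}\sum_{n=1}^{1/\varepsilon}n^{1-d}.$$

This is of order $1$ for $d=1$, of order $|\log\varepsilon|$ for $d=2$, and of order $\varepsilon^{2-d}$ for $d\ge3$.

**Theorem IV.1.** *Let $\psi_\varepsilon=\bigotimes_xv_{\bar m(0,\varepsilon x)}$.*

1. *In every dimension, $\sum_x\langle q_x\rangle_t\le C\kappa$ on $[0,T]$.*
2. *Let $d\le3$. Given $t_1,\dots,t_k\in[0,T]$ and smooth $\phi_1,\dots,\phi_k$, let $\eta_l$ solve $\partial_t\eta_l=\mathcal L\eta_l$ with $\eta_l(t_l)=\phi_l\wedge\bar m(t_l)$. Let $c_l(r)$ represent $\eta_l(0,r)$. Then*
$$\big\langle\psi_\varepsilon,\,e^{\mathrm i\Phi_{t_1}(\phi_1)}\cdots e^{\mathrm i\Phi_{t_k}(\phi_k)}\psi_\varepsilon\big\rangle=\exp\Big(-\frac12\sum_l\|c_l\|_{L^2}^2-\sum_{l<l'}\langle c_l,c_{l'}\rangle_{L^2}\Big)+O(\varepsilon^{1/2}).$$

The limit is the correlation function of a Bose field that obeys the linearised equation on the background $\bar m$ and starts in the Fock vacuum.

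### A. Estimates for bilinear terms

For each edge $e$ from $x$ to $y=x+\mathbf e_j$, choose $g_e=\exp(\varepsilon\zeta_e)$, with $\zeta_e$ uniformly bounded, such that $\operatorname{Ad}_{g_e}\bar m_x=\bar m_y$. The twisted coupling

$$\tilde h_e=\pi_y(g_e)\,h^0_e\,\pi_y(g_e)^{-1}=|\lambda|^2-(\operatorname{Ad}_{g_e}S_x)\cdot S_y$$

annihilates $v_{\bar m_x}\otimes v_{\bar m_y}$. Let $\tilde\Pi_e$ project onto its kernel, and put

$$\mathcal K=\varepsilon^{-2}\sum_e\tilde h_e,\qquad\mathcal N=\kappa+\sum_xq_x,\qquad\mathcal Q=\mathcal K+\mathcal N .$$

We write $A\approx A'$ if

$$|\langle A-A'\rangle|\le C\langle\mathcal Q\rangle^{1/2}\langle\mathcal N\rangle^{1/2}$$

in every unit vector $\psi$, uniformly in $t$ and $\varepsilon$. In particular, constants of order $\varepsilon^{2-d}$ are $\approx0$.

**Lemma IV.2.** *Let the vectors $\xi_x,\xi_e$ and the matrices $\mathsf T_e$ be uniformly bounded, and write $x,y$ for the ends of $e$.*

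1. *We have $\varepsilon\sum_x\xi_x\cdot X_x\approx0$. If each $\xi_x$ is normal to $\mathcal O$ at $\bar m_x$, then $\sum_x\xi_x\cdot X_x\approx0$.*
2. *We have $\sum_eX_x\cdot\mathsf T_eX_y\approx0$.*
3. *We have $\varepsilon^{-1}\sum_e\xi_e\cdot(X_x\wedge X_y)\approx0$.*

**Proof.** Write $X_x=b_x+b_x^*+q_xX_xq_x$, where $b_x=(1-q_x)S_xq_x$.

*Part 1.* The first claim follows from the Cauchy–Schwarz inequality and $\varepsilon^{2-d}\le\kappa$. A normal vector $\xi_x$ belongs to the stabiliser algebra of $\bar m_x$. So $\xi_x\cdot b_x=0$, which gives the second claim.

*Part 2.* Apart from the products $b_xb_y$ and their adjoints, every term has a factor $q$ on both sides, and these terms are bounded by $C\mathcal N$. Taking components, it remains to bound $\sum_xa_xb_{x+\mathbf e_j}$, where $a_x=a_xq_x$ is a bounded operator at the site $x$.

Let $\varrho$ be the uniform distribution on $\{0,\dots,\lfloor1/(2\varepsilon)\rfloor-1\}^d$. Join $0$ to each of these points by a monotone lattice path within bounded distance of the straight segment, and average over the paths. This gives a unit flow $\vartheta$ from $0$ to $\varrho$ with $0\le\vartheta_e\le C(1+|e|)^{1-d}$. Thus,

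$$\|\vartheta\|_1\le C\varepsilon^{-1},\qquad\|\vartheta\|_2^2\le C\varepsilon^{d-2}\kappa .$$

Telescoping $b$ along the flow that starts at $x+\mathbf e_j$, we obtain

$$\sum_xa_xb_{x+\mathbf e_j}=\sum_zA_zb_z-\sum_eA_e\,(b_{e_+}-b_{e_-}),$$

$$A_z=\sum_x\varrho_{z-x-\mathbf e_j}a_x,\qquad A_e=\sum_x\vartheta_{e-x-\mathbf e_j}a_x .$$

This flow never visits $x$, so $A_e$ acts trivially on the ends $e_\pm$ of $e$. Operators at different sites commute, so $\|[A_e,A_e^*]\|\le C\|\vartheta\|_2^2$, and similarly for $A_z$. Young's inequality now gives

$$\sum_z\|A_z^*\psi\|^2\le C\langle\mathcal N\rangle,\qquad\sum_e\big(\|A_e\psi\|^2+\|A_e^*\psi\|^2\big)\le C\varepsilon^{-2}\langle\mathcal N\rangle .\tag{4.1}$$

The first bound takes care of $\sum_zA_zb_z$.

Up to a term $O(\varepsilon)q_{e_+}$, the difference $b_{e_+}-b_{e_-}$ is the conjugate by $\pi_{e_+}(g_e)$ of an operator that is odd under exchange. Hence

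$$b_{e_+}-b_{e_-}=\tilde\Pi_e^\perp O(1)+O(1)\tilde\Pi_e^\perp+O(\varepsilon)q_{e_+},$$

where all factors act on $e$ and commute with $A_e$. The sum over $e$ is thus bounded by

$$C\sum_e\big(\|A_e\psi\|+\|A_e^*\psi\|\big)\big(\|\tilde h_e^{1/2}\psi\|+\varepsilon\|q_{e_+}\psi\|\big).$$

The second bound in (4.1) completes part 2.

*Part 3.* By part 2, we may replace each summand by $A=\xi_e\cdot(\operatorname{Ad}_{g_e}X_x\wedge X_y)$. Under $\pi_y(g_e)$, this operator is conjugate to a component of $(S_x-\bar m_x)\wedge(S_y-\bar m_x)$. The latter is odd under exchange, so $\tilde\Pi_eA\tilde\Pi_e=0$.

The $\mathfrak g_{\mathbb C}$-components of $(S-\lambda)v$ lie in the root spaces of $R_\lambda$, and these commute. So $A$ also annihilates $v_{\bar m_x}\otimes v_{\bar m_y}$. The two facts together give

$$|\langle A\rangle|\le C\|\tilde h_e^{1/2}\psi\|\,\big(\|q_x\psi\|+\|q_y\psi\|\big),$$

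and summation over $e$ proves the claim. □

### B. Proof of Theorem IV.1

Insert $S=\bar m+X$ into $H-\mathcal K$, using $h^0_e-\tilde h_e=((\operatorname{Ad}_{g_e}-1)S_x)\cdot S_y$. The constant term is $\varepsilon^{-d}\mathcal E(\bar m)+O(\varepsilon^{2-d})$. The coefficient of $X_x$ is $B(t,\varepsilon x)+O(\varepsilon^2)$. The bilinear terms are those of Lemma IV.2. Therefore,

$$H-\varepsilon^{-d}\mathcal E(\bar m)-\sum_xB\cdot X_x\approx\mathcal K .$$

By (2.1), $-\bar m_x\cdot X_x$ is comparable to $q_x$. For $\ell=B+M\bar m$ with $M$ large, the relative energy

$$\mathcal R=H-\varepsilon^{-d}\mathcal E(\bar m)-\sum_x\ell\cdot X_x+M\kappa$$

thus satisfies $C^{-1}\mathcal Q\le\mathcal R\le C\mathcal Q$.

The Heisenberg equation of motion is exactly

$$\mathrm i[H,S_x]=\Big(\mathsf f+\sum_{j,\pm}(\mathsf A_j-\varepsilon^{-2})S_{x\pm\mathbf e_j}\Big)\wedge S_x .$$

We pair it with a smooth field $\phi(t,r)$ and expand in $X$. The constant and linear terms are second-order accurate discretisations of (2.7) and of $\mathcal L$. The bilinear terms are $\varepsilon^{-2}\sum_e(\phi_x-\phi_y)\cdot(X_x\wedge X_y)$ and terms with bounded coefficients. Lemma IV.2 gives

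$$\big(\partial_t+\mathrm i[H,\,\cdot\,]\big)\sum_x\phi\cdot X_x\approx\sum_x(\partial_t\phi+\mathcal L^*\phi)\cdot X_x .\tag{4.2}$$

By (2.9), it follows that $\partial_t\mathcal R+\mathrm i[H,\mathcal R]\approx0$. Gronwall's lemma, applied to all states and in both time directions, yields

$$C^{-1}\mathcal Q(0)\le e^{\mathrm itH}\mathcal Q(t)e^{-\mathrm itH}\le C\mathcal Q(0).\tag{4.3}$$

As $\mathcal Q(0)\psi_\varepsilon=\kappa\psi_\varepsilon$, this proves part 1.

For part 2, choose smooth fields $\phi_l(s)$ with $\phi_l(s)\wedge\bar m(s)=\eta_l(s)$ and $\phi_l(t_l)=\phi_l$. By (2.8), the field $\partial_s\phi_l+\mathcal L^*\phi_l$ is normal. Integrating (4.2), and using Lemma IV.2 and (4.3), gives

$$\pm\big(\Phi_{t_l}(\phi_l)-\Phi_0(\phi_l(0))\big)\le C\varepsilon^{d/2}\mathcal Q(0).\tag{4.4}$$

For $|s|\le1$, the unitary $\exp(\mathrm is\varepsilon^{d/2}\sum_x\phi\cdot X_x)$ is a product of one-site rotations. Conjugation by it changes $q_x$ by $O(\varepsilon^{d/2})$. It changes $\tilde h_e^{1/2}$ by $O(\varepsilon^{1+d/2})$, because $h^0$ is invariant and $\phi$ is smooth. So it increases $\mathcal Q$ by at most a constant factor. By (4.3),

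$$e^{-\mathrm is\Phi_t(\phi)}\mathcal Q(0)e^{\mathrm is\Phi_t(\phi)}\le C\mathcal Q(0).\tag{4.5}$$

We now replace the fields in the correlation function by their time-zero counterparts, one at a time, using

$$e^{\mathrm i\Phi}-e^{\mathrm i\Phi'}=\mathrm i\int_0^1e^{\mathrm is\Phi}(\Phi-\Phi')e^{\mathrm i(1-s)\Phi'}ds .$$

By (4.4) and (4.5), each replacement costs $O(\varepsilon^{d/2}\kappa)$. This is $O(\varepsilon^{1/2})$ for $d\le3$.

At time zero, the expectation factorises over the sites. The vector $-\mathrm i\,\phi\cdot(S-m)v_m$ represents $\phi\wedge m$. The factor at $x$ is therefore

$$1-\varepsilon^d\Big(\frac12\sum_l|c_l|^2+\sum_{l<l'}\langle c_l,c_{l'}\rangle\Big)(\varepsilon x)+O(\varepsilon^{3d/2}).$$

Taking the product over $x$ completes the proof. □

## V. Conclusions and perspectives

The rigidity of the representation theory of a compact group does not prevent a Born–Oppenheimer approximation. For ferromagnets, the small parameter can be taken from the graph, and conservation of energy enforces local coherence. The classical field equation then follows from the unitary dynamics. For the Heisenberg coupling on Hermitian symmetric orbits in $d\le3$, so does the quantum field theory on its solutions.

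Proposition II.5 and Remark III.4 bear on the use of coherent state expectation values as effective Hamiltonians. At fixed spin, the fast modes can change the classical equation at leading order, even when every spin is asymptotically in a coherent state.

Several questions remain open. Our states have microscopic energy $O(\varepsilon^2)$ per site, so fixed positive temperatures are not covered. After a singularity has formed, Theorem III.1 does not select a unique weak solution. We have no fluctuation theorem for general flag manifolds or for $d\ge4$. Finally, the proofs use a non-negative interaction that is minimised exactly by aligned coherent states. An extension to a gravitational Hamiltonian would need a substitute for this property.
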